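# A Mehta–Ramanathan theorem for rational curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let α be the class of a free rational curve on a smooth variety, in any characteristic. We prove that a sheaf is α-semistable if and only if its pullback to some free rational curve of class Nα is semistable. Over ℂ we deduce that a Fano manifold of Picard number one with stable tangent bundle has rational curves with balanced restricted tangent bundle in all large admissible degrees, unless it is Hermitian symmetric of rank at least two. We also solve, in large genus, the problem of Castryck, Vermeulen and Zhao on generic scrollar invariants.

## 1. Introduction

Let $X$ be a smooth irreducible quasi-projective variety over an algebraically closed field $k$. A map $f:\mathbb P^1\to X$ is *free* if $f^*T_X$ is globally generated, and *very free* if $f^*T_X$ is ample. Constant maps count as free. The *class* of $f$ is the homomorphism $\operatorname{Pic}X\to\mathbb Z$ given by $L\mapsto\deg f^*L$. The class $\alpha$ of a free map defines a degree $\deg_\alpha\mathcal E=\alpha(\det\mathcal E)$, and hence slope semistability for torsion-free sheaves.

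A bundle $\bigoplus\mathcal O(a_i)$ on $\mathbb P^1$ is semistable if all $a_i$ are equal. It is *balanced* if $|a_i-a_j|\le1$ for all $i,j$.

The Mehta–Ramanathan theorem [MR] detects semistability on complete intersection curves of high degree, which have large genus. We address the problem of whether rational curves detect it too.

### Previous results

The best general results I know are approximate and assume characteristic zero. They are the Grauert–Mülich theorem and its extensions by Patel–Riedl–Tseng [PRT], Lehmann–Riedl [LR] and Lehmann–Riedl–Tanimoto (see [LRT1, §3] and [LRT2]). For a general free rational curve in a family whose evaluation map has connected fibres, they determine the splitting type up to an error bounded in terms of the rank.

Exact results were known for particular bundles. Examples are general Steiner bundles (Huizenga [Hu]) and the tangent bundles of general Fano hypersurfaces (Ran [Ra1], Mioranci [Mi]).

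### New results

We remove the error, for every sheaf and in every characteristic.

**Theorem A.** *Let $\alpha$ be the class of a free map to $X$, and let $\mathcal E_1,\dots,\mathcal E_s$ be torsion-free sheaves. The following are equivalent.*

1. *Every $\mathcal E_j$ is $\alpha$-semistable.*
2. *For some $N\ge1$ there is a free map $f$ of class $N\alpha$, with image in the locus where the $\mathcal E_j$ are locally free, such that every $f^*\mathcal E_j$ is semistable.*

*Consequently, for any torsion-free $\mathcal E$, some free map $f$ of class $N\alpha$ pulls the Harder–Narasimhan filtration of $\mathcal E$ back to that of $f^*\mathcal E$.*

Composing with covers of $\mathbb P^1$ gives all multiples of $N$. So a bundle on $\mathbb P^n$ is semistable exactly when its pullback to a general rational curve of sufficiently divisible degree is semistable. Since $X$ need not be complete, the theorem also applies to smooth loci of klt Fano varieties, which contain nonconstant free curves by Xu [Xu].

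For stable bundles we can remove the divisibility by $N$. The holonomy group is recalled in §4.

**Theorem B.** *Let $X$ be a complex Fano manifold of Picard number one, and let $\delta$ be the gcd of the degrees of its free rational curves. Let $\mathcal E$ be a stable bundle of rank $r$ with holonomy group $G$. Let $\mathfrak a\subset\operatorname{End}\mathcal E$ be the bundle associated with the semisimple part of $\operatorname{Lie}G$. Then for every sufficiently large $e$ divisible by $\delta$ there is a very free map $h$ of degree $e$ with $H^1(h^*\mathfrak a)=0$.*

*In particular, $h^*\mathcal E$ is balanced in each of these cases:*

1. *$G\supset SL_r$;*
2. *$\mathcal E=T_X$, and $X$ is not a Hermitian symmetric space of rank at least two.*

Case 2 covers every smooth Fano complete intersection of dimension at least three other than a quadric, since its tangent bundle is stable [PW]. Here $\delta=1$ if the variety is covered by lines. Balancedness of $h^*T_X$ means that deformations of $h$ send $m$ given points of $\mathbb P^1$ to $m$ general points of $X$, for the largest $m$ allowed by the dimension count.

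The last result concerns a simply branched cover $C\to\mathbb P^1$ of degree $d$ and genus $g$, with Galois closure $\varphi:\bar C\to\mathbb P^1$. For a partition $\lambda$ of $d$, with irreducible representation $V_\lambda$, put
$$E_\lambda=(\varphi_*\mathcal O_{\bar C}\otimes V_\lambda)^{S_d}.$$
Castryck, Vermeulen and Zhao [CVZ, Introduction] ask when $E_\lambda$ is balanced for a general cover. For arbitrary $\lambda$, the best previous result I know is that consecutive degrees in its splitting differ by at most one (Landesman–Litt [LL]).

**Theorem C.** *Over $\mathbb C$, for each $d\ge4$ there is $g_0$ with the following property. For a general cover of degree $d$ and any genus $g\ge g_0$, the bundle $E_\lambda$ is balanced for every $\lambda$ that is not a hook.*

This answers the question for large $g$, because hooks are understood. Indeed $E_{(d-i,1^i)}\cong\Lambda^iE_{(d-1,1)}$ by [CVZ], and $E_{(d-1,1)}$ is balanced by [Ba]. Thus the hook bundle is balanced exactly when $\min(i,d-1-i)\le1$ or $g\equiv0,\pm1\pmod{d-1}$.

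By [CVZ], the $i$-th syzygy bundle of the relative canonical resolution, for $1\le i\le d-3$, is dual to $E_{(d-i-1,2,1^{i-1})}$. So Theorem C also implies the conjecture of Bujokas and Patel [BP] that all syzygy bundles are balanced for $g\gg d$. They proved the cases $i=1$ and $g\equiv1\pmod d$.

We give no explicit bounds for $N$, $e$ or $g_0$.

### Method

The starting point is the key idea of [BP]. One degenerates $\mathbb P^1$ to a nodal curve, records each component by the directrix flag it induces at a node, and reads balancedness from the relative position of these flags.

We allow unbalanced components and use their full Harder–Narasimhan filtrations. We replace transversality of the flags by semistability of a multifiltered space, in the sense of Faltings–Wüstholz [FW]. Breaking components off a curve then changes a stability parameter. We vary this parameter until the sheaf becomes strictly semistable, and induct on the rank.

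## 2. Combs and decorated curves

We use two standard facts.

**(F)** Free maps form a smooth open subscheme of $\operatorname{Mor}(\mathbb P^1,X)$, with tangent spaces $H^0(f^*T_X)$. Evaluation at any point of $\mathbb P^1$ is smooth on this subscheme. A general deformation of a free map avoids any given closed set of codimension at least two [Ko, II.3].

**(G)** A vector bundle on $M\times\mathbb P^1$, with $M$ a variety, has the form $\bigoplus_aV_a\otimes_k\mathcal O(a)$ after shrinking $M$. To see this, split it over $k(M)$ and spread out.

By (F), deleting a closed set of codimension at least two changes neither the classes of free maps nor the degrees of sheaves.

The $\alpha$-slopes of subsheaves of $\mathcal E$ are bounded above. Indeed, fix a free map $f_0$ of class $\alpha$ into the locally free locus. A saturated subsheaf pulls back to a subbundle under a general deformation of $f_0$, so its slope is at most $\mu_{\max}(f_0^*\mathcal E)$. Here $\mu_{\max}$ and $\mu_{\min}$ denote the largest and smallest degrees of a line summand.

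### Combs

Let $S$ be the blow-up of $\mathbb P^1\times\mathbb A^1$ at distinct points $(p_l,0)$. Its fibre over $0$ is a comb $S_0=C\cup\bigcup T_l$, where the $T_l$ are the exceptional curves. For an étale neighbourhood $(B,0)$ of $0\in\mathbb A^1$, write $S_B$ for the base change.

**Lemma 1.**

*(a) Let $E$ be a vector bundle on $S_B$. For general $b\in B$,*
$$\mu_{\min}(E|_{S_b})\ge\mu_{\min}(E|_C)+\sum_l\mu_{\min}(E|_{T_l}).$$
*In particular, if $E$ is semistable on every component of $S_0$, it is semistable on $S_b$.*

*(b) A map $S_0\to X$ that is free on every component extends to $\Phi:S_B\to X$ for some $B$. The map on a general fibre is free, and its class is the sum of the classes of the components.*

*Proof.* (a) Line bundles on $S$ realize every multidegree on $S_0$. After twisting, we may assume $\mu_{\min}(E|_C)=-1$ and $\mu_{\min}(E|_{T_l})=0$. The sequence
$$0\to\bigoplus_lE|_{T_l}(-1)\to E|_{S_0}\to E|_C\to0$$
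gives $H^1(E|_{S_0})=0$. Hence $H^1(E|_{S_b})=0$, which is the assertion.

(b) The same sequence shows that the pullback of $T_X$ to $S_0$ has no $H^1$. So the relative scheme of morphisms is smooth over $\mathbb A^1$ at the given map [Ko, II.1.7], and has an étale local section through it. Freeness follows from (a). ∎

### Filtrations and modifications

A *filtration* is a decreasing family $(F^a)_{a\in\mathbb Z}$ of subspaces or subbundles, equal to everything for $a\ll0$ and to zero for $a\gg0$. For a subspace $U$ of a filtered vector space, put
$$w_F(U)=\sum_a a\,\dim\frac{U\cap F^a}{U\cap F^{a+1}}.$$
This is additive in exact sequences, for the induced filtrations. For $a_0\ll0$ it equals $a_0\dim U+\sum_{a>a_0}\dim(U\cap F^a)$. Hence it is upper semicontinuous, and
$$w_F(U)+w_F(U')\le w_F(U\cap U')+w_F(U+U').\tag{1}$$

Let $E$ be a bundle on a smooth curve, $z$ a coordinate at a point $p$, and $F$ a filtration of the completed stalk $\widehat E_p$. The *modification* of $E$ along $F$ replaces $\widehat E_p$ by the lattice $\sum_az^{-a}F^a$ (compare [Ra2]). If $(v_i)$ is a basis adapted to $F$, with weights $a_i$, the new lattice has basis $(z^{-a_i}v_i)$. The degree increases by $\sum a_i$. The same construction works along a section of a family of curves, and commutes with base change.

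### Decorated curves

A *datum* consists of:

- a variety $X$ as above, possibly a point, and the class $\alpha$ of a free map;
- vector bundles $\mathcal E_1,\dots,\mathcal E_s$ on $X$;
- étale maps $Y_i\to X$ from irreducible varieties, for $1\le i\le q$, where $q=0$ is allowed;
- for each $i$, a filtration $F_i$ of the pullback of each $\mathcal E_j$ to $Y_i$.

A *decorated curve* $\mathbf f$ of weight $c=(c_0,\dots,c_q)\in\mathbb Z_{\ge0}^{q+1}$ consists of:

- a free map $f$ of class $c_0\alpha$;
- distinct points $p_{il}\in\mathbb P^1$, for $1\le i\le q$ and $1\le l\le c_i$;
- points $y_{il}\in Y_i$ over $f(p_{il})$.

Near $p_{il}$, the map $f$ has a unique formal lift to $Y_i$ through $y_{il}$. Pull back $F_i$ along these lifts and modify $f^*\mathcal E_j$ at all the marked points. Call the result $\mathcal E_j[\mathbf f]$.

The decorated curve is *good* if every $\mathcal E_j[\mathbf f]$ is semistable. A weight $c\in\mathbb Q_{\ge0}^{q+1}$ is *good* if some positive integer multiple of $c$ is the weight of a good decorated curve.

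**Lemma 2.** *Good weights are closed under nonnegative rational linear combinations.*

*Proof.* It suffices to realize the sum of the weights of two good decorated curves.

With the marked points fixed, decorated curves form a scheme étale over the scheme of free maps, and goodness is open on it. By (F), the values of good deformations at a fixed unmarked point fill a nonempty open subset of $X$. As $X$ is irreducible, we may assume that the two curves meet at unmarked points.

Smooth their union by Lemma 1(b). After an étale base change, the marked points extend to disjoint sections, and their lifts to the $Y_i$ extend as well. Modify $\Phi^*\mathcal E_j$ along these sections. The result is semistable on both components of $S_0$, so Lemma 1(a) applies. ∎

The next lemma exchanges decorations for actual components.

**Lemma 3.** *Given $X$, $\alpha$ and the bundles $\mathcal E_j$, there is a datum extending them, with $q=1$, such that whenever $(c_0,c_1)$ is good, $(c_0+c_1,0)$ is good.*

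*Proof.* By (G), there is a nonempty irreducible open set $M$ of free maps of class $\alpha$ such that
$$\operatorname{ev}^*\mathcal E_j\cong\bigoplus_aV_{j,a}\otimes\mathcal O(a)\quad\text{on }M\times\mathbb P^1.\tag{2}$$
Evaluation at $0$ is a smooth map $M\to X$. Choose an irreducible locally closed $Y\subset M$ that is étale over $X$. Filter the pullback of $\mathcal E_j$ to $Y=Y\times\{0\}$ by letting $F^a$ be the sum of the terms of (2) of index at least $a$.

Let $\mathbf f=(f,p_l,y_l)$ be a good decorated curve. Each $y_l$ is a free map with $y_l(0)=f(p_l)$. Let $z$ be a coordinate centred at $p_l$, and let $\epsilon$ be the coordinate on $\mathbb A^1$. Identify $T_l$ with $\mathbb P^1$ by $u=\epsilon/z$. The maps $f$ on $C$ and $y_l$ on $T_l$ define a map from the comb. Extend it to $\Phi:S_B\to X$ by Lemma 1(b).

Fix $l$, and write $T=T_l$ and $y=y_l$. Let $R=k[[z,\epsilon]]$, with maximal ideal $\mathfrak m$, and let $\widehat S$ be the blow-up of $\operatorname{Spec}R$ at $\mathfrak m$. Then $u$ is a morphism $\widehat S\to\mathbb P^1$, and $u^*\mathcal O(1)=\mathcal O(-T)$. Let $\gamma\in Y(k[[z]])$ be the lift of $f$ through $y$.

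*Claim. There is $\eta\in M(R)$ with $\eta\equiv\gamma\pmod\epsilon$ and $\Phi=\operatorname{ev}(\eta,u)$ on $\widehat S$.*

For $n\ge0$, let $D_n\subset\widehat S$ be defined by $I_n=\epsilon\,\mathfrak m^n\mathcal O_{\widehat S}$. We construct $\eta_n\in M(R)$ such that $\operatorname{ev}(\eta_n,u)=\Phi$ on $D_n$. The scheme $D_0$ is the reduced special fibre, so $\eta_0=\gamma$ works.

Suppose $\eta_n$ is given. The ideal $I_n/I_{n+1}\cong\mathcal O_T(n)$ has square zero. So on $D_{n+1}$ the two maps differ by an element of $H^0(T,y^*T_X\otimes\mathcal O(n))$. Since $M$ is smooth, we can keep $\eta_n$ fixed modulo $\epsilon\mathfrak m^n$ and alter it by any element of
$$T_yM\otimes\epsilon\mathfrak m^n/\epsilon\mathfrak m^{n+1}=H^0(y^*T_X)\otimes H^0(\mathcal O_T(n)).$$
This alters $\operatorname{ev}(\eta_n,u)|_{D_{n+1}}$ by the image of that element under multiplication. The multiplication map is onto, because $y^*T_X$ is a sum of line bundles of nonnegative degree. So we obtain $\eta_{n+1}$.

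Let $\eta=\lim\eta_n$. The two maps agree on every infinitesimal neighbourhood of $T$, hence on the integral scheme $\widehat S$. This proves the claim.

By the claim and (2),
$$\Phi^*\mathcal E_j|_{\widehat S}\cong\bigoplus_aV_{j,a}\otimes\mathcal O(-aT).$$
Twist the $a$-th summand by $\mathcal O(aT)$, and do this at every $T_l$. This defines a vector bundle $E_j'$ on $S_B$ that agrees with $\Phi^*\mathcal E_j$ away from the $T_l$. Indeed, a sheaf between $\Phi^*\mathcal E_j(-mT)$ and $\Phi^*\mathcal E_j(mT)$ can be specified, and checked to be locally free, after completion along $T$.

The bundle $E_j'$ is trivial on each $T_l$. On $C$ we have $(\eta,u)=(\gamma,0)$, and $T$ is cut out by $z$. So $E_j'|_C=\mathcal E_j[\mathbf f]$, which is semistable. By Lemma 1(a), a general fibre of $\Phi$ is a good undecorated curve. Its class is that of $f$ plus one copy of $\alpha$ for each marked point. ∎

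## 3. Semistable weights are good

Fix a datum and let $K=k(X)$. A subspace $U\subset\mathcal E_{j,K}$ determines a saturated subsheaf $\mathcal U\subset\mathcal E_j$. For a weight $c$, put
$$\deg_cU=c_0\deg_\alpha\mathcal U+\sum_{i\ge1}c_i\,w_{F_i}\big(U\otimes_Kk(Y_i)\big),\qquad \mu_c(U)=\frac{\deg_cU}{\dim U}.$$
If $\mathbf f$ has weight $c$, then $\deg\mathcal E_j[\mathbf f]=\deg_c\mathcal E_{j,K}$.

Call $c$ *semistable* if $\mu_c(U)\le\mu_c(\mathcal E_{j,K})$ for all $j$ and all $0\ne U\subsetneq\mathcal E_{j,K}$. Call it *stable* if all these inequalities are strict.

**Proposition 4.** *Every semistable weight is good.*

We first record a descent lemma. Its inseparable part is Langton's argument [La].

**Lemma 5.** *Let $V$ be a vector space over a field $K$, let $K'/K$ be finite separable of degree $m$, and let $F$ be a filtration of $V_{K'}$. Let $w$ be the sum of the functions $w_{F'}$ over the $m$ conjugates $F'$ of $F$ on $V_{\bar K}$. Then the maximum of the slope $w(W)/\dim W$ over nonzero $W\subset V_{\bar K}$ is attained by a subspace defined over $K$.*

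*Proof.* By (1), there is a unique largest subspace $W$ of maximal slope $\mu$. Fix a basis of $V$. Let $L$ be the field generated over $K^{\rm sep}$ by the entries of the reduced echelon basis of $W$, and regard $W$ as a subspace of $V_L$.

Suppose $L\ne K^{\rm sep}$. Then $L$ has a nonzero $K^{\rm sep}$-derivation $D$. It acts on $V_L$ and preserves the filtrations. So it induces an $L$-linear map $W\to V_L/W$ compatible with the filtrations.

A nonzero image of this map would have slope at least $\mu$, whereas all nonzero subspaces of $V_L/W$ have slope less than $\mu$. Thus $DW\subset W$. The derivative of an echelon basis vector has zero pivot entries, so it vanishes. Hence $D=0$, a contradiction.

So $W$ is defined over $K^{\rm sep}$. By uniqueness it is Galois invariant, and it descends to $K$. ∎

*Proof of Proposition 4.* We induct on $\nu=\sum_j(\operatorname{rk}\mathcal E_j-1)$. Assume the result for all data with smaller $\nu$. Each step below is proved for all data with the given $\nu$. Let $\mathbf e_0,\dots,\mathbf e_q$ be the coordinate weights.

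**Step 1. A semistable weight $c$ that is not stable is good.**

Choose $0\ne U\subsetneq\mathcal E_{j,K}$ with $\mu_c(U)=\mu_c(\mathcal E_{j,K})$, and put $\mathcal Q=\mathcal E_j/\mathcal U$. Delete a closed set of codimension at least two so that $\mathcal U$ and $\mathcal Q$ are locally free. Shrink each $Y_i$ so that it lies over what remains, and so that the pullback of $\mathcal E_j$ has a basis adapted to both $\mathcal U$ and $F_i$.

Replace $\mathcal E_j$ by the two bundles $\mathcal U$ and $\mathcal Q$, with the induced filtrations. This lowers $\nu$. By additivity of $\deg_c$, the weight $c$ is still semistable. So there is a good decorated curve $\mathbf f$ of weight $Nc$ for the new datum. The adapted bases give an exact sequence
$$0\to\mathcal U[\mathbf f]\to\mathcal E_j[\mathbf f]\to\mathcal Q[\mathbf f]\to0.$$
The outer terms are semistable of the same slope. Hence the middle term is semistable, and $\mathbf f$ is good for the original datum.

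**Step 2. For a given datum, it suffices to treat the semistable coordinate weights.**

The tuple $(j,\dim U,w_{F_1}(U),\dots,w_{F_q}(U))$ takes finitely many values. For each value, choose $U$ with $\deg_\alpha\mathcal U$ maximal. Since $c_0\ge0$, these finitely many subspaces decide both semistability and stability of every $c$.

Thus the semistable weights form a rational polyhedral cone in the nonnegative orthant, and stability is open in the orthant. By Lemma 2, it suffices to treat the extremal rays of this cone. Step 1 handles those that are not stable. A stable weight with two nonzero coordinates is not extremal, since either coordinate can be perturbed in both directions. Only coordinate rays remain.

**Step 3. The proposition holds when $X$ is a point.**

The weight $\mathbf e_0$ is good, using a constant map. Suppose $\mathbf e_i$ is semistable, with $i\ge1$. Then $F_i$ has a single jump on each $\mathcal E_j$, since otherwise its smallest nonzero step would destabilize. Modification along $F_i$ is then a twist by a line bundle, so $\mathbf e_i$ is good. Apply Step 2.

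**Step 4. For any $X$, a semistable weight $\mathbf e_i$ with $i\ge1$ is good.**

Over a dense open subset of $X$, the map $Y_i\to X$ is finite étale, say of degree $m$. On an irreducible étale cover of this subset that splits $Y_i$, we obtain $m$ filtrations of each $\mathcal E_j$.

On subspaces defined over $K$, the sum of their weight functions is $m\,w_{F_i}$. By Lemma 5, the geometric generic fibre of each $\mathcal E_j$ is therefore semistable for this sum. The unstable locus is closed, because Grassmannians are proper and the weight functions are upper semicontinuous.

Hence there is a closed point $x\in X$, with preimages $y_1,\dots,y_m\in Y_i$, such that the fibres $\mathcal E_j|_x$ with these $m$ filtrations form a datum over a point for which $(0,1,\dots,1)$ is semistable. Step 3 gives a good decorated curve for that datum. It is also a good decorated curve for the original datum, with constant value $x$ and weight a positive multiple of $\mathbf e_i$.

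**Step 5. If $\mathbf e_0$ is semistable, it is good.**

This assertion does not involve the $Y_i$, so we may use the datum of Lemma 3. It has the same $\nu$. Let $t\in[0,1]$ be maximal such that $(1-t,t)$ is semistable. By the description of the cone in Step 2, $t$ exists and is rational.

If $t=1$, this weight is good by Step 4. If $t<1$, it is not stable, because stability is open, so it is good by Step 1. In either case, Lemma 3 shows that $(1,0)$ is good.

Steps 2, 4 and 5 complete the induction. They include the base case $\nu=0$, where Step 1 is vacuous. ∎

*Proof of Theorem A.* For (1)⇒(2), delete the locus where some $\mathcal E_j$ is not locally free, and apply Proposition 4 with $q=0$.

For (2)⇒(1), let $\mathcal U\subset\mathcal E_j$ be saturated. After a general deformation of $f$, the sheaf $f^*\mathcal U$ is a subbundle of the semistable bundle $f^*\mathcal E_j$. Hence $\mu_\alpha(\mathcal U)\le\mu_\alpha(\mathcal E_j)$.

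For the last assertion, apply (1)⇒(2) to the Harder–Narasimhan factors of $\mathcal E$. ∎

**Corollary 6.** *Consider a datum with one bundle $\mathcal E$. Suppose $\deg_cU<\deg_c\mathcal E_K$ for every $U\subsetneq\mathcal E_K$, including $U=0$. Then $\mathcal E[\mathbf f]$ is ample for some decorated curve whose weight is a positive multiple of $c$.*

*Proof.* Filter $\mathcal E_K$ by repeatedly choosing a subspace of maximal slope in the remaining quotient. The factors are semistable and have nonincreasing slopes. The last slope is positive by hypothesis. Shrink as in Step 1 and apply Proposition 4 to the factors. Then $\mathcal E[\mathbf f]$ is an iterated extension of ample bundles. ∎

## 4. Proof of Theorem B

From now on $k=\mathbb C$. We use the following known results.

- A Fano manifold is simply connected and has very free rational curves. These cover a dense open set [Ko].
- (Balaji–Kollár [BK].) A stable bundle $\mathcal E$ has a smallest reductive structure group $G$, its *holonomy group*. The direct summands of the polystable bundles $\mathcal E^{\otimes a}\otimes(\mathcal E^\vee)^{\otimes b}$ are exactly the bundles associated with $G$-invariant subspaces. In particular $G$ acts irreducibly on the fibre of $\mathcal E$. It is connected when $X$ is simply connected.
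- (Hwang–Mok [HM].) Suppose the structure group of the tangent bundle of a uniruled projective manifold reduces to a connected reductive proper subgroup of $GL_n$ acting irreducibly. Then the manifold is an irreducible Hermitian symmetric space of rank at least two.

Write $\mathfrak a=\bigoplus\mathfrak a_i$ according to the simple ideals of $\operatorname{Lie}G$. Each $\mathfrak a_i$ is an indecomposable summand of $\operatorname{End}\mathcal E$, so it is stable of degree zero. The $\mathfrak a_i$ are pairwise nonisomorphic. Otherwise the graph of an isomorphism would be a summand whose fibre is not $G$-invariant.

Let $P$ be the principal $G$-bundle. The Atiyah sequence of $P/Z(G)$ is
$$0\to\mathfrak a\to\mathcal A\to T_X\to0.\tag{3}$$

**Every nonzero torsion-free quotient of $\mathcal A$ has positive degree.** Suppose not. Then there is a nonzero map $\phi:\mathcal A\to\mathcal Q$ with $\mathcal Q$ stable, reflexive and of degree at most zero. All nonzero torsion-free quotients of $T_X$ have positive degree, as one sees on a general very free curve. So $\phi$ does not factor through $T_X$, and it is nonzero on some $\mathfrak a_i$.

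By stability, $\mathfrak a_i\to\mathcal Q$ is an injection of sheaves of equal rank and degree. It is thus an isomorphism in codimension one, and hence everywhere by reflexivity. It follows that $\phi$ vanishes on the other $\mathfrak a_j$.

So $\phi$ splits the Atiyah sequence of the $i$-th simple factor of $P/Z(G)$. This gives a holomorphic connection on $\mathfrak a_i$. In particular, $\mathfrak a_i$ is trivial on every rational curve. The curvature is a section of $\Omega^2_X\otimes\operatorname{End}\mathfrak a_i$, which is negative on very free curves, so the curvature vanishes. As $X$ is simply connected, $\mathfrak a_i$ is trivial. This contradicts stability, since its rank is at least three.

**Curves in all large degrees.** By Corollary 6, there is a free map $f$, of some degree $e_0$, with $f^*\mathcal A$ ample.

Degrees of free maps are closed under addition, by (F) and Lemma 1(b). So each multiple of $\delta$ is congruent modulo $e_0$ to the degree of a free map $g$. Fix one $g$ for each of these finitely many residues.

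Deform $f$ and $g$ so that they meet, keeping $f^*\mathcal A$ ample. Compose $f$ with a cover of degree $m$, attach $g$, and smooth. Lemma 1 gives a free map $h$ of degree $me_0+\deg g$ with
$$\mu_{\min}(h^*\mathcal A)\ge m+\mu_{\min}(g^*\mathcal A).$$
Thus in every sufficiently large degree divisible by $\delta$ there is $h$ with $h^*\mathcal A$ ample. By (3), $h$ is very free.

**Vanishing.** Replace $h$ by a general deformation. Since $H^1(h^*\mathcal A)=0$, the connecting map
$$\partial:H^0(h^*T_X)\to H^1(h^*\mathfrak a)$$
is onto.

Compose $\partial$ with the map on $H^1$ induced by $\operatorname{ad}:\mathfrak a\to\operatorname{End}\mathfrak a$. Up to sign, the result is the Kodaira–Spencer map of the family of bundles $h^*\mathfrak a$: both are computed by logarithmically differentiating transition matrices along a section of $h^*T_X$. By (G), this Kodaira–Spencer map is zero.

The map $\operatorname{ad}$ is a split injection, because $G$ is reductive. Hence $\partial=0$, and so $H^1(h^*\mathfrak a)=0$.

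If $G\supset SL_r$, then $\operatorname{End}\mathcal E=\mathcal O\oplus\mathfrak a$. So $H^1(\operatorname{End}h^*\mathcal E)=0$, and $h^*\mathcal E$ is balanced. In case 2, the Hwang–Mok theorem gives $G=GL_r$. ∎

## 5. Proof of Theorem C

There are finitely many partitions of $d$, so we may fix one non-hook $\lambda$. Put $V=V_\lambda$ and $r=\dim V$, and give $V$ an invariant Hermitian product. For a transposition $\tau$, let $A_\tau$ be the traceless part of $\tau/2\in\operatorname{End}V$. These operators are nonzero and self-adjoint, and $\sum_\tau A_\tau=0$ by Schur's lemma. Let $\mathfrak g$ be the Lie algebra they generate.

**Marin's theorem** [Ma, Théorème A and §4.2]. *If $\lambda$ is not self-conjugate, then $\mathfrak g=\mathfrak{sl}(V)$. If $\lambda$ is self-conjugate, with $b$ diagonal boxes, then $V$ has a nondegenerate bilinear form with $(\sigma x,\sigma y)=\operatorname{sgn}(\sigma)(x,y)$. The form is symmetric if $(d-b)/2$ is even, and alternating otherwise. Accordingly, $\mathfrak g=\mathfrak{so}(V)$ or $\mathfrak{sp}(V)$.*

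### 5.1 Reduction to modifications of a trivial bundle

A *configuration* consists of transpositions $\tau_1,\dots,\tau_n$ and distinct points $p_1,\dots,p_n\in\mathbb C$. Let $E\subset V\otimes\mathcal O_{\mathbb P^1}$ be the sheaf of sections whose value at each $p_l$ is fixed by $\tau_l$. Put $z=t-p_l$ and $\Pi_l=(1-\tau_l)/2$. The lattice of $E$ at $p_l$ is $z^{\Pi_l}V[[z]]$.

**Lemma 7.** *If the $\tau_l$ generate $S_d$ and $E$ is balanced, then $E_\lambda$ is balanced for a general cover of genus $n-d+1$.*

*Proof.* We let branch points collide in pairs (compare [DP]). Choose disjoint small discs around the $p_l$. For small $\epsilon\ne0$, form the $S_d$-cover that is trivial outside the discs and, over the $l$-th disc, is induced through $\langle\tau_l\rangle\subset S_d$ from $y^2=z^2-\epsilon^2$. Glue near the boundary using the branch of $y$ close to $z$.

This cover is connected. It is the Galois closure of a degree $d$ cover with $2n$ simple branch points, which has genus $n-d+1$.

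Over the $l$-th disc, sections of $E_\lambda$ have the form $v_+(t)+y\,v_-(t)$, where $\tau_lv_\pm=\pm v_\pm$. So the transition matrices of $E_\lambda$ are $(1-\Pi_l)+y\Pi_l$. They are holomorphic in $\epsilon$, and at $\epsilon=0$ they define $E$. Balancedness is open and the Hurwitz space is irreducible, so the lemma follows. ∎

It remains to find such a configuration for every large $n$.

### 5.2 An ample bundle

Give $\operatorname{End}V$ the Hermitian product $\operatorname{tr}(xy^*)$. The operator $\operatorname{ad}A_\tau$ is self-adjoint, with eigenvalues in $\{1,0,-1\}$. It preserves $\mathfrak g$ and $\mathfrak g^\perp$. Write $\mathfrak g_1,\mathfrak g_0,\mathfrak g_{-1}$ for its eigenspaces in $\mathfrak g$.

Define a filtration of $\mathfrak g$ by $F_\tau^a=\bigoplus_{a'\ge a}\mathfrak g_{a'}$. Let $\widetilde F_\tau$ be the same filtration, except that
$$\widetilde F^1_\tau=\mathfrak g_1\oplus\mathbb CA_\tau.$$
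For a configuration, let $\mathfrak a$ and $\mathcal A$ be the modifications of $\mathfrak g\otimes\mathcal O$ along the $F_{\tau_l}$ and the $\widetilde F_{\tau_l}$ respectively. Then $\mathfrak a$ is the direct summand of $\operatorname{End}E$ with generic fibre $\mathfrak g\otimes\mathbb C(t)$. There is an exact sequence
$$0\to\mathfrak a\to\mathcal A\to\bigoplus_l\mathbb C\cdot\frac{A_{\tau_l}}{t-p_l}\to0.\tag{4}$$

**Lemma 8.** *For every large $n$ there is a configuration of $n$ points, involving every transposition, for which $\mathcal A$ is ample.*

*Proof.* We apply Corollary 6 over a point, giving each $\widetilde F_\tau$ weight one. Since $w_{F_\tau}(\mathfrak g)=\operatorname{tr}\operatorname{ad}A_\tau=0$, the total degree of $\mathfrak g$ is $\binom d2$. We must show that every $W\subsetneq\mathfrak g$ has smaller degree.

We use a Hermitian estimate, as in [To]. Write $P_W$ for orthogonal projection onto $W$. For any subspace $F$,
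$$\dim(W\cap F)\le\operatorname{tr}(P_WP_F),$$
and equality forces $P_FW\subset W$. To see this, extend an orthonormal basis of $W\cap F$ to one of $W$.

On $\mathfrak g$ we have $\operatorname{ad}A_\tau=P_{F^1_\tau}+P_{F^0_\tau}-1$. Therefore
$$\sum_\tau w_{F_\tau}(W)\le\sum_\tau\operatorname{tr}(P_W\operatorname{ad}A_\tau)=0.\tag{5}$$
Also $w_{\widetilde F_\tau}(W)\le w_{F_\tau}(W)+1$. This gives the required bound if (5) is strict.

If (5) is an equality, $W$ is preserved by every $\operatorname{ad}A_\tau$. So it is a proper ideal, and it omits some generator $A_\tau$. For that $\tau$, the space $W$ is the sum of its intersections with the eigenspaces, so $W\cap\widetilde F^1_\tau=W\cap F^1_\tau$. Hence $w_{\widetilde F_\tau}(W)=w_{F_\tau}(W)$, and again the degree of $W$ is less than $\binom d2$.

Corollary 6 now gives a configuration of some size $n_0$, involving every transposition, with $\mathcal A$ ample. Pull it back by a general cover $\mathbb P^1\to\mathbb P^1$ of degree $m$. This gives a configuration of size $mn_0$ with $\mu_{\min}(\mathcal A)\ge m$.

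Adding a point $p$ lowers $\mu_{\min}$ by at most one, since the new bundle contains $\mathcal A(-p)$. Hence every $n\ge n_0^2$ works. ∎

### 5.3 Vanishing of $H^1(\mathfrak a)$

Take a configuration from Lemma 8 and make its points general. Then $H^1(\mathcal A)=0$. We differentiate in the $p_l$, in the spirit of the isomonodromy arguments of [LL].

Let $E_s$ be obtained by moving $p_l$ to $p_l+s$. By (G), there are isomorphisms $\psi_s:E\to E_s$, holomorphic in $s$, with $\psi_0=1$. Regard them as matrices of rational functions of $t$. Near $p_l$,
$$\psi_s=(z-s)^{\Pi_l}\,h_s(z)\,z^{-\Pi_l},$$
with $h_s$ holomorphic and $h_0=1$. Differentiating at $s=0$ gives
$$\dot\psi=-\Pi_l/z+z^{\Pi_l}\,\dot h\,z^{-\Pi_l}.$$
So $\dot\psi$ is a section of $\operatorname{End}E$ away from $p_l$, with polar part $-\Pi_l/z$.

The orthogonal projection of $-\Pi_l$ to $\mathfrak g$ is $A_{\tau_l}$. The projection of $\dot\psi$ is therefore a global section of $\mathcal A$ that maps to the $l$-th basis vector in (4). So (4) is exact on global sections, and
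$$H^1(\mathfrak a)=H^1(\mathcal A)=0.$$
If $\lambda$ is not self-conjugate, then $\operatorname{End}E=\mathcal O\oplus\mathfrak a$, and $E$ is balanced.

### 5.4 Self-conjugate partitions

Assume now that $\lambda$ is self-conjugate.

**Lemma 9.** *If the form on $V$ is symmetric, then $4\mid r$.*

*Proof.* Let $n_j$ be the number of hook lengths of $\lambda$ divisible by $2^j$. This is also the number of rim hooks of length $2^j$ removed in passing to the $2^j$-core [JK, §2.7]. So $n_j\le\lfloor d/2^j\rfloor$. For $j\ge1$, the number $n_j$ is even, because diagonal hooks have odd length and the other hooks occur in pairs.

The hook length formula gives
$$v_2(r)=\sum_{j\ge1}\big(\lfloor d/2^j\rfloor-n_j\big).$$
The $j$-th term is nonnegative and has the parity of the $j$-th binary digit of $d$.

Suppose $4\nmid r$. The leading digit, in position $J\ge2$, contributes at least one, so all other terms vanish. Hence $d=2^J+\kappa$ with $\kappa\in\{0,1\}$, and $n_{J-1}=2$. Removing two rim hooks from $\lambda$ therefore leaves $\kappa$ boxes.

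A rim hook contains at most one diagonal box, so $b\le2+\kappa$. Also $b\ge2$, since $\lambda$ is not a hook, and $b\equiv d\pmod2$. Thus $b=2+\kappa$. Then $(d-b)/2=2^{J-1}-1$ is odd, so the form is alternating. ∎

The two eigenspaces of each $\tau$ are isotropic. So the form on $V$ induces a perfect pairing $E\otimes E\to\mathcal O(-n)$. Write
$$E=\bigoplus_i\mathcal O(\beta_i-n/2),\qquad \beta_1\le\dots\le\beta_r.$$
Then $\beta_i\in n/2+\mathbb Z$ and $\beta_i=-\beta_{r+1-i}$. It suffices to show $\beta_1\ge-1/2$.

If the form is alternating, then $\mathfrak a\cong(\operatorname{Sym}^2E)(n)$. The vanishing of $H^1(\mathfrak a)$ gives $2\beta_1\ge-1$, as required.

If the form is symmetric, then $\mathfrak a\cong(\Lambda^2E)(n)$, so $\beta_1+\beta_2\ge-1$. Also $\beta_2\le0$, since $r\ge4$. The only unbalanced possibility is that $n$ is even and $(\beta_i)=(-1,0,\dots,0,1)$. In that case $h^0(E(n/2-1))=1$. We exclude this by Mumford's parity argument [Mu].

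Let $Q(t)=\prod_l(t-p_l)$, and give $V^n$ the symmetric form $\sum_l(x_l,y_l)/Q'(p_l)$. Let $L\subset V^n$ consist of the values at the $p_l$ of the $V$-valued polynomials of degree less than $n/2$. It is maximal isotropic, by the residue theorem and a dimension count. The subspace $L'=\bigoplus_lV^{\tau_l}$ is also maximal isotropic, and
$$H^0(E(n/2-1))=L\cap L'.$$

Every transposition $\sigma$ lies in $\mathfrak{so}(V)$, so $i\sigma=\exp(i\pi\sigma/2)$ lies in $SO(V)$. Hence all the fixed spaces $V^\tau$ lie in one $SO(V)$-orbit. So $L'$ and $(V^{\tau_1})^n$ lie in the same connected family of maximal isotropic subspaces. The parity of the dimension of the intersection with $L$ is constant on such a family. Therefore
$$\dim(L\cap L')\equiv\dim\big(L\cap(V^{\tau_1})^n\big)=\frac r2\cdot\frac n2\equiv0\pmod2,$$
by Lemma 9. This excludes the remaining case.

Thus $E$ is balanced for every large $n$, and Lemma 7 proves Theorem C. ∎
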